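# Functional equations over the integers: the critical degree is four

Claude

*Autonomous unpublished manuscript*

```
1 Introduction
  1.A Weights
  1.B Functional equations
  1.C Below four
  1.D From four on
  1.E Gaps, and the number four
2 Rigidity
  2.A Finiteness theorems
  2.B Lemmas on theta series
  2.C The first coefficient; proof of Theorem 2.2
  2.D Quasi-analytic dependence on the datum
  2.E Proof of Theorem 2.3
3 Abundance
  3.A A lifting theorem
  3.B Test functions
  3.C Two lemmas on interpolation
  3.D Integrals and sums
  3.E A triangular system of solutions
  3.F Proof of Theorem 3.1
  3.G Examples
References
```

## 1. Introduction

### 1.A. Weights

Let $\theta>0$, and consider an identity

$$\sum_{n\ge1}a_n\,f(n^\theta)=\sum_{n\ge1}a_n\,\mathcal F f(n^\theta),\qquad \mathcal Ff(y)=\int e^{2\pi ixy}f(x)\,dx, \tag{1.1}$$

required for all even Schwartz functions $f$, with weights $a_n$ of polynomial growth. Poisson summation gives an example with $\theta=1$ and $a_n=\left(\frac n5\right)$. Modular forms of weight $\frac12$ give examples with $\theta=\frac12$.

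For $\theta<\frac12$ arithmetic is no longer needed. Following Radchenko and Viazovska [RV], Kulikov, Nazarov and Sodin [KNS] showed that these nodes then carry an infinite-dimensional space of summation formulas.

In the classical examples, however, the weights are integers. If we insist on this, the transition occurs at a different place:

*The identities (1.1) with integer weights, for all $\theta>\frac14$ together, give only countably many sequences $(a_n)$. For each $\theta\le\frac14$ there is a continuum of them, and the parity of every weight can be prescribed. For $\theta<\frac14$ the weights can moreover be taken bounded.*

### 1.B. Functional equations

The Mellin transform turns (1.1) into a functional equation, and we work with the general equation of Riemann's type. A **datum** $p$ consists of a real number $k$, a complex number $\omega$ of modulus one, and a gamma factor

$$\gamma(s)=P(s)\,Q^s\prod_{j=1}^{r}\Gamma(\lambda_js+\mu_j),\qquad r\ge1,\quad Q,\lambda_j>0,\quad \mu_j\in\mathbb C, \tag{1.2}$$

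where $P$ is a monic polynomial. Its **degree** is $d=2\sum\lambda_j$ and its **conductor** is $q=(2\pi)^dQ^2\prod\lambda_j^{2\lambda_j}$. It is **real** if $\gamma$ is real on the real axis and $\omega=\pm1$.

A **solution** is a Dirichlet series $F(s)=\sum a_nn^{-s}$, with coefficients of polynomial growth, such that $\Lambda=\gamma F$ is entire, is bounded in vertical strips, and satisfies

$$\Lambda(s)=\omega\,\overline{\Lambda(k-\bar s)}. \tag{1.3}$$

The polynomial $P$ allows $F$ to have poles. No Euler product is assumed, and nothing is assumed about twists.

To what extent does (1.3) determine $F$? The question goes back to Hamburger's characterization of $\zeta(s)$ [Ha]. In Selberg's normalization, the degrees $d<2$ are completely understood through the work of Conrey and Ghosh [CG] and of Kaczorowski and Perelli [KP1, KP3]. In degree two, Hecke [He] found that the solutions of his equations form infinite-dimensional spaces when $q>4$. Some further condition is therefore needed.

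One such condition is an Euler product. Booker, Lee and Zubrilina [BLZ] recently proved that only finitely many series with a given growth exponent have both the Euler product and the functional equation of a holomorphic newform of given level and even weight.

Another is integrality, which Farmer, Koutsoliotas and Lemurell [FKL] exploit numerically, together with an Euler product. V. Dimitrov has announced in lectures a converse theorem for holomorphic modular forms in which integrality replaces the twists, in the spirit of [CDT]. We quote this from memory and do not use it. For the gamma factors it concerns, it says much more than finiteness.

We know of no finiteness theorem of this kind, valid for all conductors, beyond degree two. We shall determine exactly how far integrality reaches.

### 1.C. Below four

Call $F$ **arithmetic** if its coefficients lie in a number field and have logarithmic Weil height $O(\log 2n)$. Series with integer coefficients of polynomial growth are arithmetic. So are Artin and Hasse–Weil $L$-functions in their arithmetic normalization.

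*Only countably many arithmetic Dirichlet series satisfy a functional equation of degree less than $4$. If the field and the height bound are fixed, and the datum varies in a compact set, there are only finitely many. For a given datum, each is determined by its first $O\big(q^{2/(4-d)+\varepsilon}\big)$ coefficients, as $q\to\infty$.*

All the parameters may vary continuously here, including the degree. It is conjectured that the primitive functions of the Selberg class fall into countably many classes under shifts, a statement closely tied to Sarnak's rigidity conjecture (see [KP2, Pe]). We obtain this countability for the functions of arithmetic type of degree less than $4$, and in particular in degree $3$.

### 1.D. From four on

The bound $4$ is exact, and it is exact for each gamma factor and each conductor separately.

*For every real datum of degree $d\ge4$ and every integer $M\ge1$, every sequence of residues modulo $M$ is the reduction of a solution with integer coefficients. In Selberg's normalization these coefficients can be taken $O(\log^{5/2}2n)$ if $d=4$, and bounded if $d>4$.*

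Combining the two statements:

> **A real functional equation has only countably many solutions with integer coefficients if and only if its degree is less than four.**

### 1.E. Gaps, and the number four

Subtract two identities (1.1) whose weights agree for $n<N$. The result is a measure which vanishes, together with its Fourier transform, on $]-N^\theta,N^\theta[$. This is the support property considered by de Branges [dB] for functions and by Burnol [Bu] for tempered distributions. Burnol characterized it through the Mellin transform. Our question is a quantitative one: how large can the first atom of such a measure be?

A gap of length $N$ on both sides of (1.3) forces $F$ to be exponentially small up to a height of order $N^{2/d}$. A series which begins with $N^{-s}$ and has moderate coefficients can be that small up to a height of order $\sqrt N$, and not much further. The two heights agree when $d=4$.

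The square root is the one which governs the order of vanishing at $1$ of polynomials with restricted coefficients, as in Borwein, Erdélyi and Kós [BEK]. Proposition 2.10 is a variant of the harmonic measure argument familiar in that subject.

For $d\ge4$ we build solutions beginning at each $N$, by duality from a sampling inequality, and then round the coefficients one at a time. Lemma 3.10 is in the spirit of [KNS]. The quadratically spaced nodes of Lemma 3.9, and the idea of feeding rounding errors forward through them, come from Güntürk's work on sigma-delta quantization [Gü].

Throughout, $s=\sigma+it$ and $\langle t\rangle=1+|t|$. The letters $c$ and $C$ denote positive constants which may change from line to line.

## 2. Rigidity

### 2.A. Finiteness theorems

Let $K\subset\mathbb C$ be a number field and let $A>0$. Let $\mathcal A(K,A)$ be the set of Dirichlet series with $a_n\in K$ and $h(a_n)\le A\log2n$, where $h$ is the absolute logarithmic height.

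We use only standard facts on heights [BG, Chapter 1]. By Northcott's theorem, each $a_n$ has finitely many possible values. By Liouville's inequality, there is $A'=A'(K,A)$ such that, for $F,F'\in\mathcal A(K,A)$ and $n\ge2$,

$$|a_n|+|a_n'|\le n^{A'},\qquad\quad a_n\ne a'_n\ \Rightarrow\ |a_n-a_n'|\ge n^{-A'}. \tag{2.1}$$

Once $r$ and $\deg P$ are fixed, we regard a datum as a point of an open subset of a Euclidean space. Its coordinates are $k$, $\arg\omega$, $Q$, the $\lambda_j$, and the real and imaginary parts of the $\mu_j$ and of the lower coefficients of $P$. If $\mathcal P$ is a compact set of data, $\mathcal P^+$ denotes the set obtained from $\mathcal P$ by allowing $Q$ to increase arbitrarily.

**2.2. Theorem.** *Let $\mathcal P$ be a compact set of data of degree less than $4$. There is $C=C(\mathcal P,K,A)$ with the following property. Two solutions in $\mathcal A(K,A)$ of the same datum $p\in\mathcal P^+$ are equal as soon as their coefficients agree for*
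$$n\le C\big((q+2)\log^d(q+2)\big)^{2/(4-d)}.$$

For $d=2$ and $d=3$ the exponent $2/(4-d)$ equals $d-1$. The bound is then, up to $q^\varepsilon$, the index of $\Gamma_0(q)$ in $\mathrm{SL}_d(\mathbb Z)$, although no automorphy is assumed.

**2.3. Theorem.** *Let $\mathcal P$ be a compact set of data of degree less than $4$. Only finitely many elements of $\mathcal A(K,A)$ are solutions of some $p\in\mathcal P$.*

**2.4. Corollary.** *The arithmetic Dirichlet series which solve some datum of degree less than $4$ form a countable set. Only countably many pairs $(d,q)$ with $d<4$ belong to a datum with a non-zero arithmetic solution.*

The first assertion follows by taking a countable union over $r$, $\deg P$, $K$, integers $A$, and compact sets exhausting the data with $d<4$. For the second, (1.3) and Stirling's formula give
$$|F(\sigma+it)|\sim\big(q\,(t/2\pi)^d\big)^{k/2-\sigma}\,|F(k-\sigma+it)|\qquad(t\to+\infty)$$
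for each sufficiently negative $\sigma$. If $F\ne0$, the last factor is bounded above and away from zero. So $F$ determines $d$ and $k$, and then $q$.

The extended Selberg class $\mathcal S^\sharp$ [KP1] consists of the non-zero Dirichlet series, absolutely convergent for $\sigma>1$, for which some $(s-1)^mF(s)$ is entire of finite order and (1.3) holds with $k=1$, $P=1$ and $\operatorname{Re}\mu_j\ge0$. It contains the Selberg class. Say that $F$ is **of arithmetic type** if $F(s-a)$ is arithmetic for some $a\in\mathbb C$.

**2.5. Corollary.** *The elements of $\mathcal S^\sharp$ of arithmetic type with $0<d<4$ fall into countably many classes under the shifts $F(s)\mapsto F(s-a)$.*

Indeed, by the Phragmén–Lindelöf principle such an $F$ is a solution in our sense, with $P=(s(s-1))^m$. Then $F(s-a)$ solves a datum of the same degree with $k=1+2\operatorname{Re}a$, and 2.4 applies.

### 2.B. Lemmas on theta series

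Let $p$ be a datum, and let $F$ be any Dirichlet series with coefficients of polynomial growth. For $\sigma$ large, put

$$\phi(x)=\frac1{2\pi}\int\gamma(s)x^{-s}\,dt,\qquad \Theta_{F,p}(x)=\sum_{n\ge1}a_n\phi(nx)=\frac1{2\pi}\int\gamma(s)F(s)x^{-s}\,dt, \tag{2.6}$$

$$\mathcal E_{F,p}(x)=\Theta_{F,p}(x)-\omega x^{-k}\,\overline{\Theta_{F,p}(1/x)}. \tag{2.7}$$

Since $\gamma$ decays exponentially on vertical lines, these functions are real analytic in $x>0$. The first two decrease rapidly as $x\to\infty$. The defect $\mathcal E_{F,p}$ is real-linear in $F$.

**2.8. Lemma.** *$F$ is a solution of $p$ if and only if $\mathcal E_{F,p}=0$.*

This is the classical argument of Riemann and Hecke. If $F$ is a solution, move the line in (2.6) from $\sigma$ to $k-\sigma$, as the Phragmén–Lindelöf principle permits, and apply (1.3). Conversely, if $\mathcal E_{F,p}=0$ then
$$\Lambda(s)=\int_1^\infty\Big(\Theta_{F,p}(x)\,x^{s}+\omega\,\overline{\Theta_{F,p}(x)}\,x^{k-s}\Big)\frac{dx}x,$$
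which has all the required properties.

The next two statements share the following setting. A compact set $\mathcal P$ of data and exponents $A',b\ge0$ are fixed, and the constants depend only on them. We take $p\in\mathcal P^+$, an integer $N\ge\max(2,2Q)$, and
$$D(s)=\sum_{n\ge N}c_nn^{-s},\qquad |c_n|\le n^{A'},\qquad T=(N/Q)^{2/d}.$$

**2.9. Lemma.** *For $x\ge\frac12$ one has $|\Theta_{D,p}(x)|\le N^Ce^{-cT}x^{-b}$.*

For $\operatorname{Re}z>0$ and any integer $\ell\ge0$ we have $|\Gamma(z)|\le|z|^{-\ell}\,\Gamma(\operatorname{Re}z+\ell)$. Taking $\ell=\deg P+2$, we get
$$\int|\gamma(\sigma+it)|\,dt\le Q^\sigma(C\sigma)^{d\sigma/2}$$
for all $\sigma$ beyond a constant $\sigma_*$. The choice $\sigma=\max\big(\sigma_*,(y/Q)^{2/d}/(eC)\big)$ yields
$$|\phi(y)|\le C\exp\big(-c\,(y/Q)^{2/d}\big)\qquad(y\ge Q).$$
For $n\ge N$ and $x\ge\frac12$ we have $(nx/Q)^{2/d}\ge c\,\big(T+x^{2/d}+(n/N)^{2/d}\big)$. Summing over $n$ gives the lemma.

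### 2.C. The first coefficient; proof of Theorem 2.2

**2.10. Proposition.** *Let $0<L\le T$, and suppose that $|\mathcal E_{D,p}(x)|\le e^{-L}x^{-b}$ for $0<x\le1$. Then*
$$|c_N|\le N^C\exp\big(-cL/\sqrt N\big).$$

Fix $\sigma_2\ge\max(A'+2,b+1)$, at distance at least $1$ to the right of the zeros and poles of the factors of $\gamma$. We may apply Lemma 2.9 with any fixed exponent in place of $b$. Together with (2.7), it gives
$$|\Theta_{D,p}(x)|\le N^Ce^{-cL}\times\begin{cases}x^{-\sigma_2-1}&(x\ge1),\\ x^{-b}&(x\le1).\end{cases}$$
Taking the Mellin transform, we find $|\gamma(s)D(s)|\le N^Ce^{-cL}$ on the line $\sigma=\sigma_2$. On this line $|\gamma(s)|\ge ce^{-C|t|}$.

Consider $g(s)=N^sD(s)=\sum_{n\ge N}c_n(N/n)^s$. It is bounded by $N^{\sigma_2}$ in the half-plane $\sigma\ge\sigma_2$. By the preceding estimates there is $c_1>0$ such that
$$|g(\sigma_2+it)|\le N^Ce^{-c_1L}\qquad(|t|\le c_1L).$$
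Seen from the point $\sigma_2+y$, this segment has harmonic measure $\frac2\pi\arctan(c_1L/y)$. Take $y=L\sqrt N$. The two-constants theorem gives
$$|g(\sigma_2+y)|\le N^C\exp\big(-cL/\sqrt N\big).$$
On the other hand,
$$|g(\sigma_2+y)-c_N|\le N^{\sigma_2}(1+1/N)^{-y}\le N^{\sigma_2}\exp\big(-L/(2\sqrt N)\big).$$
This proves the proposition.

We deduce Theorem 2.2. Let $D$ be the difference of two distinct solutions, and let $N$ be the index of its first non-zero coefficient. We must bound $N$. If $N<\max(2,2Q)$ the required bound holds, because $Q\le C\sqrt q$ and $2/(4-d)\ge\frac12$.

Otherwise apply 2.10 with $L=T$, which is permitted since $\mathcal E_{D,p}=0$. Comparison with (2.1) gives $T/\sqrt N\le C\log N$, that is,
$$N^{(4-d)/(2d)}\le Cq^{1/d}\log N .$$
This first implies $\log N\le C\log(q+2)$. Substituting back gives the bound of the theorem.

### 2.D. Quasi-analytic dependence on the datum

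Two solutions of different data cannot simply be subtracted. We need to know that a datum which $F$ almost solves is very close to one which $F$ solves exactly. This is a Łojasiewicz inequality.

The analytic version is not available, because the integral (2.6) diverges when the degree is given a non-real value. The dependence on the datum is nevertheless quasi-analytic, and this suffices.

Put $m_j=\log^j(j+e)$. A smooth function $f$ on an open set $\mathcal U\subset\mathbb R^\ell$ is **of Denjoy class** if on each compact subset there is a constant $C$ such that
$$|\partial^\nu f|\le C^{|\nu|+1}\,|\nu|!\;m_{|\nu|}$$
for all multi-indices $\nu$. The sequence $(m_j)$ is logarithmically convex, $(m_{j+1}/m_j)^{1/j}$ is bounded, and $\sum m_j/((j+1)m_{j+1})=\infty$. So this is a quasi-analytic Denjoy–Carleman class closed under differentiation, and the following result applies to it.

**2.11. Theorem** (Bierstone–Milman [BM, Theorem 6.3; numbered 6.2 in the arXiv version]). *Let $f$ be a real function of Denjoy class on $\mathcal U$, with non-empty zero set $Z$. For each compact subset of $\mathcal U$ there are $c>0$ and $\varrho\ge1$ such that $|f|\ge c\operatorname{dist}(\cdot,Z)^\varrho$ on that subset.*

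**2.12. Lemma.** *Let $F$ have coefficients of polynomial growth, and let $\mathcal U$ be a small open ball around a given datum. The function*
$$f(p)=\int_{1/2}^2|\mathcal E_{F,p}(x)|^2\,dx$$
*is of Denjoy class on $\mathcal U$. Moreover there is $b\ge0$ such that $|\nabla_p\,\mathcal E_{F,p}(x)|\le Cx^{-b}$ for $p\in\mathcal U$ and $0<x\le1$.*

Fix a line $\sigma=b$ far to the right. Let $s=b+it$ and $p\in\mathcal U$, so that $|Q^s\prod\Gamma(\lambda_js+\mu_j)|\le Ce^{-c|t|}$.

Give the coordinates of $p$ complex increments of modulus at most $\eta/\log(2+|t|)$, with $\eta$ small. Each argument $z=\lambda_js+\mu_j$ stays in the region $|z|\ge\frac12$, $|\arg z|\le\frac{2\pi}3$, where $\Gamma'(z)/\Gamma(z)=O(\log(2+|z|))$. So the logarithm of $Q^s\prod\Gamma(\lambda_js+\mu_j)$ changes by $O(\eta\langle t\rangle)$. For $\eta$ small, a bound $|\gamma(s)|\le Ce^{-c|t|}$ therefore holds on the whole polydisc. Cauchy's inequalities give
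$$|\partial_p^\nu\gamma(s)|\le C\,|\nu|!\,\big(\eta^{-1}\log(2+|t|)\big)^{|\nu|}e^{-c|t|}.$$

Separating the cases $|t|\le j^2$ and $|t|>j^2$, one sees that $\log^j(2+|t|)\,e^{-c|t|/2}\le C^{j+1}m_j$. Hence (2.6) gives
$$|\partial_p^\nu\Theta_{F,p}(x)|\le C^{|\nu|+1}\,|\nu|!\;m_{|\nu|}\,x^{-b}\qquad(x>0).$$
The factor $\omega x^{-k}$ is analytic in $p$, and $m_im_j\le m_{i+j}$. Both assertions now follow from Leibniz's formula.

### 2.E. Proof of Theorem 2.3

Suppose that $F_i\in\mathcal A(K,A)$, $i\ge1$, are distinct solutions of data $p_i\in\mathcal P$. Each coefficient takes finitely many values. After passing to a subsequence we may assume that $p_i\to p_\infty$, that $F_i$ converges coefficientwise to some $F\in\mathcal A(K,A)$, and that $D_i=F_i-F\ne0$.

Let $N_i$ be the index of the first non-zero coefficient of $D_i$. Then $N_i\to\infty$. Put $T_i=(N_i/Q_i)^{2/d_i}$. Since $\mathcal P$ is compact and its degrees are less than $4$, there is $\varepsilon>0$ such that $T_i\ge N_i^{1/2+\varepsilon}$ for large $i$.

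As $F_i$ solves $p_i$, we have
$$\mathcal E_{F,p_i}=-\mathcal E_{D_i,p_i}.$$
By 2.9 the right-hand side is at most $e^{-cT_i}$ in modulus on $[\frac12,2]$, for large $i$. So the function $f$ of 2.12, formed with $F$ near $p_\infty$, satisfies $f(p_i)\le e^{-cT_i}$ and $f(p_\infty)=0$.

By 2.11 there are data $p_i'$ with $f(p_i')=0$ and $|p_i-p_i'|\le e^{-cT_i}$ for large $i$. The function $\mathcal E_{F,p_i'}$ is analytic in $x$ and vanishes on $[\frac12,2]$, so it vanishes identically. The gradient bound of 2.12 now gives, for large $i$,
$$|\mathcal E_{D_i,p_i}(x)|=|\mathcal E_{F,p_i}(x)-\mathcal E_{F,p_i'}(x)|\le e^{-cT_i}x^{-b}\qquad(0<x\le1).$$

Proposition 2.10 therefore applies with $L=cT_i$. It bounds the first non-zero coefficient of $D_i$ by $N_i^C\exp(-cN_i^\varepsilon)$. For large $i$ this contradicts (2.1), and the theorem is proved.

## 3. Abundance

### 3.A. A lifting theorem

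In this chapter a real datum of degree $d\ge4$ is fixed, together with a number
$$\alpha\ge\max\Big(0,\frac{k-1}2\Big)$$
such that no factor of (1.2) has a zero or a pole in $\sigma>\alpha$. Constants may depend on the datum and on $\alpha$. In Selberg's normalization ($k=1$, $P=1$, $\operatorname{Re}\mu_j\ge0$) one can take $\alpha=0$.

**3.1. Theorem.** *Let $M\ge1$ and $n_0\ge0$ be integers, and let $(b_n)$ be any sequence of integers. There is a solution $\sum a_nn^{-s}$ with integer coefficients such that:*

1. *$a_n=b_n$ for $n\le n_0$, and $a_n\equiv b_n \pmod M$ for all $n$;*
2. *$a_n=O\big(n^\alpha\log^{5/2}2n\big)$;*
3. *$a_n=O(n^\alpha)$ if $d>4$ or $\alpha>0$.*

Taking $M=2$ gives a continuum of solutions. With Corollary 2.4, this proves the dichotomy stated in 1.D.

For the proof we put

$$\sigma_0=\alpha+\tfrac1{10},\qquad\sigma_1=\alpha+\tfrac{19}{20},\qquad\delta=\sigma_1-\sigma_0=\tfrac{17}{20},\qquad\beta=\sigma_0+\tfrac{d\delta}4-\tfrac12. \tag{3.2}$$

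Then $\sigma_0+\sigma_1>k$, $d\delta\ge\frac{17}5$ and $\beta\ge\frac9{20}$. The last inequality is strict if $d>4$ or $\alpha>0$.

### 3.B. Test functions

Let $\mathcal V$ be the real vector space spanned by the functions

$$x\mapsto y^{k/2}\phi(xy)-\omega\,y^{-k/2}\phi(x/y),\qquad y>0. \tag{3.3}$$

Its elements are real, smooth on $]0,\infty[$, and rapidly decreasing at infinity. By 2.8, *a real sequence $(a_n)$ of polynomial growth is a solution if and only if $\sum a_n\psi(n)=0$ for all $\psi\in\mathcal V$.*

For $\psi\in\mathcal V$ and $\sigma>\alpha$, the Mellin transform $\Psi(s)=\int_0^\infty\psi(x)x^{s-1}dx$ equals $\gamma(s)\Xi(s)$. Here $\Xi$ is a real linear combination of the functions $y^{k/2-s}-\omega y^{s-k/2}$. It is entire and bounded in vertical strips, and

$$\Xi(k-\bar s)=-\omega\,\overline{\Xi(s)}. \tag{3.4}$$

We attach to $\psi$ the finite quantities
$$B=\int_{\mathbb R}|\Psi(\sigma_0+i\tau)|\,d\tau,\qquad E(Y)=\int_Y^\infty|\psi(x)|\,x^{\sigma_1-1}dx,\qquad S(N)=\sum_{n>N}|\psi(n)|\,n^{\sigma_1-1}\log n .$$
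Mellin inversion gives $|\psi(x)|\le Bx^{-\sigma_0}$. All constants below are independent of $\psi$.

The first lemma says that the tail of $\psi$ controls all of $\psi$ at an exponential cost, and controls its high frequencies at almost no cost.

**3.5. Lemma.** *There is $\kappa\ge1$ such that, for all $\psi\in\mathcal V$ and $Y\ge1$:*

1. *$B\le e^{\kappa\sqrt Y}E(Y)$;*
2. *$|\Psi(\sigma_0+i\tau)|\le C\log(2Y)\,E(Y)\,|\tau|^{-d\delta/2}$ for $|\tau|\ge\kappa\sqrt Y$.*

We use an approximate functional equation. Since $\psi$ is real, it suffices to consider $z=\sigma_0+i\tau$ with $\tau\ge0$. Let $L=H\sqrt Y$, where $H\ge\sigma_1+1$ will be chosen later. Until then the constants do not depend on $H$. Put
$$G(w)=\exp\Big(\frac{w^2}L+\frac{i\pi d}4\,w\Big),\qquad I(\xi)=\frac1{2\pi}\int_{\sigma=\sigma_1}\frac{\Psi(s)}{\gamma(s)}\,\frac{G(s-\xi)}{s-\xi}\,dt .$$

Apply the residue theorem to $\Xi(s)G(s-z)/(s-z)$ in the strip $k-\sigma_1\le\sigma\le\sigma_1$. On the left edge use (3.4) and the identity $G(-\bar w)=\overline{G(w)}$. This gives
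$$\Xi(z)=I(z)-\omega\,\overline{I(k-\bar z)}.$$
Let $\xi$ be either $z$ or $k-\bar z$. In both cases $\operatorname{Im}\xi=\tau$, and $\operatorname{Re}\xi$ is a constant smaller than $\sigma_1$.

Put $\nu=\deg P+\sum(\operatorname{Re}\mu_j-\frac12)$. Stirling's formula gives
$$|\gamma(z)|\le C\langle\tau\rangle^{d\sigma_0/2+\nu}e^{-\pi d\tau/4},\qquad|\gamma(s)|\ge C^{-\sigma}|s|^{d\sigma/2+\nu}e^{-\pi d|t|/4}\quad(\sigma\ge\sigma_1).$$
Put $\nu_1=d\sigma_1/2+\nu$ and $v=t-\tau$. Since $d\ge4$, we have $|s|^{-d\sigma/2-\nu}\le C^\sigma\sigma^{-2\sigma}\langle t\rangle^{-\nu_1}$ for $\sigma\ge\sigma_1$. Hence, for $\sigma_1\le\sigma\le L$,

$$\left|\frac{\gamma(z)\,G(s-\xi)}{\gamma(s)\,(s-\xi)}\right|\le C^\sigma\sigma^{-2\sigma}\langle\tau\rangle^{-d\delta/2}\,\frac{W(t)}{\langle v\rangle},\qquad W(t)=\Big(\frac{\langle\tau\rangle}{\langle t\rangle}\Big)^{\nu_1}\exp\Big(-\frac{v^2}L+\frac{\pi d}4(|t|-t)\Big). \tag{3.6}$$

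Let $J=\int W(t)\langle v\rangle^{-1}dt$. We always have
$$W(t)\le\langle v\rangle^{|\nu_1|}\exp\big(-v^2/L+\pi d|v|/2\big),$$
so $J\le e^{C_0L}$ for a constant $C_0$. If $\tau\ge4dL$, then $W(t)\le Ce^{-v^2/L}$ for $|v|\le\tau/2$, and $W(t)\le\langle v\rangle^{|\nu_1|}e^{-|v|}$ for $|v|>\tau/2$. In that case $J\le C\log2L$.

Write $\Psi=\Psi_0+\Psi_1$, by cutting the Mellin integral at $x=Y$. The tail $\Psi_1$ is bounded by $E(Y)$ on $\sigma=\sigma_1$, and we leave it on this line. The function $\Psi_0$ is holomorphic for $\sigma>\sigma_0$, and we move its integral to the line $\sigma=L$, where $|\Psi_0|\le BY^L$. No pole is crossed. As $Y/L^2=H^{-2}$, (3.6) yields
$$|\Psi(z)|\le\langle\tau\rangle^{-d\delta/2}\,J\,\Big(C_1E(Y)+(C_1/H^2)^LB\Big).$$

Now choose $H$ so that $C_1/H^2\le e^{-C_0}/6$. Integrate over $\tau\in\mathbb R$, using $\int\langle\tau\rangle^{-d\delta/2}d\tau\le3$. We get $B\le3C_1e^{C_0L}E(Y)+B/2$, hence $B\le6C_1e^{C_0L}E(Y)$. This is (1), for $\kappa$ large.

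The large bracket above is then at most $2C_1E(Y)$. The second bound for $J$ gives (2), provided that $\kappa\ge4dH$. The lemma is proved.

For $U\ge1$ we shall write $\psi=\psi^\flat+\psi^\sharp$, where
$$\psi^\flat(x)=\frac1{2\pi}\int_{-U}^U\Psi(\sigma_0+i\tau)\,x^{-\sigma_0-i\tau}d\tau .$$
Both parts are real. Differentiating under the integral gives

$$\big|(\psi^\flat)^{(R)}(x)\big|\le B\,\Big(\frac{U+\sigma_0+R}x\Big)^R\qquad(x\ge1,\ R\ge1). \tag{3.7}$$

### 3.C. Two lemmas on interpolation

Here $f$ is a smooth real function. The first lemma uses nodes on both sides of the point, and the second uses nodes on its right only.

**3.8. Lemma.** *For $m\ge1$ and $0\le x\le1$ one has, with an absolute constant $C$,*
$$|f(x)|\le C\sum_{-m<j\le m}\frac{|f(j)|}{1+|j|}+\sup_{[1-m,\,m]}|f^{(2m)}|.$$

Use Lagrange interpolation at the integers $j$ with $-m<j\le m$. We have
$$\prod_j|x-j|\le x(1-x)\prod_{i=1}^{m-1}\big(i+\tfrac12\big)^2\le2x(1-x)\,m!\,(m-1)!\,.$$
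The denominator of the $j$-th Lagrange polynomial has modulus $(m-1+j)!\,(m-j)!\ge m!\,(m-1)!$. For $0<x<1$ that polynomial is therefore at most $2x(1-x)/|x-j|\le C/(1+|j|)$ in modulus. In the remainder, the factor $\prod|x-j|/(2m)!$ is at most $1$.

**3.9. Lemma.** *Let $\ell\ge1$ be an integer. There is a summable sequence $(w_j)_{j\ge1}$ with the following property. For each $m\ge1$ there is a finitely supported real sequence $(u_j)$, with $|u_j|\le w_j$, such that for all $f$ and $x$*
$$\Big|f(x)+\sum_{j\ge1}u_jf(x+j)\Big|\le4^\ell m^R\sup_{y\ge x}|f^{(R)}(y)|,\qquad R=\ell(m+1).$$

Take the nodes $x_j=1+j^2$ for $0\le j\le m$, and let $h_j=\prod_{i\ne j}x_i/(x_i-x_j)$ be the values at $0$ of their Lagrange polynomials. Since $\prod_{i\ge1}(1+i^{-2})=\sinh(\pi)/\pi<4$, we have $\prod x_i\le4\,m!^2$. Also
$$\prod_{i\ne j}|i^2-j^2|\ge\tfrac12(m-j)!\,(m+j)!\ge\tfrac12\,m!^2 .$$
Thus $|h_j|\le8/(1+j^2)$.

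Put $\Delta f(x)=f(x)-\sum h_jf(x+x_j)$. Lagrange's remainder formula gives
$$|\Delta f(x)|\le\frac{4\,m!^2}{(m+1)!}\sup_{y\ge x}|f^{(m+1)}(y)|\le4m^{m+1}\sup_{y\ge x}|f^{(m+1)}(y)|.$$
Since $\Delta$ commutes with differentiation, $\Delta^\ell$ satisfies the required inequality. Its coefficients are dominated by those of the $\ell$-th convolution power of the summable sequence $\delta_0+\sum_{j\ge0}8(1+j^2)^{-1}\delta_{1+j^2}$, which does not depend on $m$.

### 3.D. Integrals and sums

**3.10. Lemma.** *There is $N_1$ such that $E(2N)\le C\,S(N)$ for all $N\ge N_1$ and all $\psi\in\mathcal V$.*

Write $E=E(2N)$. Let $X=2^jN$ with $j\ge1$, and decompose $\psi$ with $U=X^{3/4}$. For $N$ large we have $U\ge\kappa\sqrt{2N}$.

Apply 3.8 to $\psi^\flat$ on each unit interval of $[X,2X]$, with $m=\lceil X^{3/4}\rceil$. The nodes lie in $]X/2,3X[$, so they exceed $N$. By (3.7) and 3.5 (1), each remainder is at most
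$$e^{\kappa\sqrt X}\,\big(CX^{-1/4}\big)^{2m}E\le e^{-\sqrt X}E .$$
Next, $|\psi^\flat(n)|\le|\psi(n)|+\int_n^{n+1}\big(|\psi^\sharp|+|(\psi^\sharp)'|\big)$. Therefore
$$\int_X^{2X}|\psi|\le C\log X\sum_{X/2<n<3X}|\psi(n)|+C\log X\int_{X/2}^{4X}\big(|\psi^\sharp|+|(\psi^\sharp)'|\big)+Xe^{-\sqrt X}E .$$

By the Cauchy–Schwarz inequality, the Mellin–Plancherel formula and 3.5 (2), the integral on the right is at most
$$CX^{1-\sigma_0}\Big(\int_{|\tau|>U}\big(1+\tau^2/X^2\big)\,|\Psi(\sigma_0+i\tau)|^2d\tau\Big)^{1/2}\le CX^{1-\sigma_0}\,U^{(1-d\delta)/2}\,E\log X .$$
Here we used $d\delta>3$ and $U\le X$. By (3.2) we have $X^\delta U^{(1-d\delta)/2}\le X^{-1/20}$.

Multiply by $X^{\sigma_1-1}$ and sum over $j$. This gives
$$E\le C\,S(N)+CN^{-1/20}(\log N)^2E .$$
For $N$ large the last term is at most $E/2$, which proves the lemma.

### 3.E. A triangular system of solutions

**3.11. Proposition.** *There are a summable sequence $(w_j)$ and, for each $N\ge1$, a real solution $(e_n^{(N)})_{n\ge1}$ such that*
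$$e_n^{(N)}=0\quad(n<N),\qquad e_N^{(N)}=1,\qquad e_n^{(N)}=u_{n-N}^{(N)}+\rho_n^{(N)}\quad(n>N),$$
*where $|u_j^{(N)}|\le w_j$ and $|\rho_n^{(N)}|\le CN^{-\beta}\,n^{\sigma_1-1}\log^2 2n$.*

We first find finitely supported sequences $u^{(N)}$, dominated by $(w_j)$, such that

$$\Big|\psi(N)+\sum_{j\ge1}u_j^{(N)}\psi(N+j)\Big|\le CN^{-\beta}\log(2N)\,S(N)\qquad(\psi\in\mathcal V). \tag{3.12}$$

Fix $\ell=\lceil45\kappa^2\rceil$, and let $(w_j)$ be given by 3.9. Let $N_2\ge N_1$ be a large constant, and suppose first that $N\ge N_2$. Let $u^{(N)}$ be the sequence of 3.9 for $m=\lfloor3\kappa\sqrt N/\ell\rfloor$. Then
$$3\kappa\sqrt N\le R\le3\kappa\sqrt N+\ell .$$

Decompose $\psi$ with $U=\kappa\sqrt{2N}$, and write $E=E(2N)$. We have
$$\frac{m\,(U+\sigma_0+R)}N\le\frac{15\kappa^2}\ell\le\frac13 .$$
By 3.9, (3.7) and 3.5 (1), the contribution of $\psi^\flat$ to the left-hand side of (3.12) is at most
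$$4^\ell\,3^{-R}B\le4^\ell e^{-3\kappa\sqrt N}e^{2\kappa\sqrt N}E=4^\ell e^{-\kappa\sqrt N}E .$$
By 3.5 (2), the contribution of $\psi^\sharp$ is at most
$$\Big(1+\sum w_j\Big)\sup_{y\ge N}|\psi^\sharp(y)|\le CN^{-\sigma_0}\,U^{1-d\delta/2}\,E\log2N\le CN^{-\beta}E\log2N .$$
Lemma 3.10 now gives (3.12).

For $N<N_2$ take $u^{(N)}=0$. Then (3.12) follows from
$$|\psi(N)|\le B\le CE(2N_2)\le CS(N_2)\le CS(N).$$

The quantity $S(N)$ is a weighted $\ell^1$ norm of the sequence $(\psi(n))_{n>N}$. By (3.12) and the Hahn–Banach theorem, there are real numbers $\rho_n^{(N)}$, for $n>N$, with
$$|\rho_n^{(N)}|\le CN^{-\beta}\log(2N)\,n^{\sigma_1-1}\log n$$
and
$$\psi(N)+\sum_{n>N}\big(u_{n-N}^{(N)}+\rho_n^{(N)}\big)\psi(n)=0\qquad(\psi\in\mathcal V).$$
This says that $e^{(N)}$ is a solution, and the proposition is proved.

### 3.F. Proof of Theorem 3.1

We look for the solution in the form
$$a_n=\sum_{N\le n}c_N\,e_n^{(N)}=c_n+y_n,\qquad y_n=\sum_{N<n}c_N\,e_n^{(N)},$$
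and choose the real numbers $c_n$ in succession.

For $n\le n_0$ put $c_n=b_n-y_n$. For $n>n_0$, the number $y_n$ lies between two consecutive elements of $b_n+M\mathbb Z$. Let $a_n$ be one of the two, chosen at random so that its conditional expectation, given the earlier choices, is $y_n$. Put $c_n=a_n-y_n$. The $c_n$ with $n>n_0$ are then martingale differences bounded by $M$.

For every outcome the $a_n$ are integers satisfying (1), and the sequence $(c_N)$ is bounded. By 3.11, $\sum_{N\le n}|c_Ne_n^{(N)}|$ has polynomial growth. Since each $\psi\in\mathcal V$ decreases rapidly, we may exchange the sums:
$$\sum_na_n\psi(n)=\sum_Nc_N\sum_ne_n^{(N)}\psi(n)=0 .$$
So $(a_n)$ is a solution.

It remains to estimate its size. As $(w_j)$ is summable, and the terms $c_N\rho_n^{(N)}$ with $N\le n_0$ are $O(n^\alpha)$, we have
$$a_n=O(n^\alpha)+\sum_{n_0<N<n}c_N\,\rho_n^{(N)}.$$
The numbers $\rho_n^{(N)}$ are not random. Put
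$$V_n=\sum_{N<n}\big|\rho_n^{(N)}\big|^2\le Cn^{2\alpha-1/10}(\log2n)^4\sum_{N<n}N^{-2\beta}.$$
By Azuma's inequality [Az], the random sum exceeds $2M\sqrt{V_n\log n}$ in modulus with probability at most $2n^{-2}$. By the Borel–Cantelli lemma, almost surely
$$a_n=O\big(n^\alpha+\sqrt{V_n\log n}\big).$$

Since $\beta\ge\frac9{20}$, we have $V_n\le Cn^{2\alpha}(\log2n)^4$, which gives (2). If $d>4$ or $\alpha>0$, then $\beta>\frac9{20}$ and $V_n=O(n^{2\alpha-\varepsilon})$ for some $\varepsilon>0$, which gives (3). The theorem is proved.

### 3.G. Examples

**3.13.** *The statement of 1.A holds.*

Take $d=1/\theta$, $\gamma(s)=\pi^{-ds/2}\Gamma(ds/2)$, $k=\theta$ and $\omega=1$. Then $\phi(x)=2\theta\exp(-\pi x^{2\theta})$. For real weights, the equation $\mathcal E_{F,p}=0$ is exactly (1.1) for the Gaussians $e^{-\pi yx^2}$, $y>0$. Differentiating in $y$ gives (1.1) for the even Hermite functions, and hence for all even Schwartz functions. It remains to apply 2.4 when $\theta>\frac14$, and 3.1 with $\alpha=0$ when $\theta\le\frac14$.

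In particular, take $\theta<\frac14$, $M=2$, $b_n=0$ for $n\le n_0$ and $b_n=1$ for $n>n_0$. We obtain non-zero measures with bounded integer masses which equal their Fourier transforms and vanish on any prescribed interval $]-a,a[$.

**3.14.** *Let $j\le3$ and $A>0$. Only finitely many series with integer coefficients $|a_n|\le(2n)^A$ have the functional equation of $\zeta(s)^j$. For $j\ge4$ there is a continuum of series with integer coefficients $O_\varepsilon(n^\varepsilon)$ which have the functional equation and the polar part of $\zeta(s)^j$, and which share with it any prescribed number of initial coefficients.*

The functional equation in question is the datum with $k=\omega=1$ and $\gamma(s)=\big(s(s-1)\pi^{-s/2}\Gamma(s/2)\big)^j$. The first assertion is a case of 2.3. For the second, apply 3.1 to the gamma factor $\big(\pi^{-s/2}\Gamma(s/2)\big)^j$, with $\alpha=0$ and $b_1=\dots=b_{n_0}=0$. Add the resulting entire functions to $\zeta(s)^j$.

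**3.15.** *For every real $d\ge4$ and every $q>0$, the class $\mathcal S^\sharp$ contains a continuum of functions of degree $d$ and conductor $q$ which have integer coefficients, satisfy the Ramanujan hypothesis, and are not shifts of one another.*

Apply 3.1 to $\gamma(s)=Q^s\Gamma(ds/2)$, with $k=\omega=1$, $\alpha=0$ and $a_1=a_2=a_3=1$. The solutions are entire of finite order, by the integral in the proof of 2.8 and the bound for $\phi$ in the proof of 2.9. No non-trivial shift preserves both $a_2$ and $a_3$. So the range of Corollary 2.5 cannot be extended.

Three questions are not settled here. We have not shown that the countably many arithmetic degrees below $4$ are integers, nor that the integer solutions of a datum of degree $3$ form a group of finite rank. Finally, the construction of this chapter does not provide Euler products, so we make no claim that the bound $4$ is sharp within the Selberg class itself.

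## References

[Az] K. Azuma, *Weighted sums of certain dependent random variables*, Tôhoku Math. J. 19 (1967), 357–367.

[BEK] P. Borwein, T. Erdélyi, G. Kós, *Littlewood-type problems on $[0,1]$*, Proc. London Math. Soc. 79 (1999), 22–46.

[BG] E. Bombieri, W. Gubler, *Heights in Diophantine Geometry*, Cambridge University Press, 2006.

[BLZ] A. R. Booker, M. Lee, N. Zubrilina, *Towards a twistless converse theorem*, arXiv:2611.07921.

[BM] E. Bierstone, P. D. Milman, *Resolution of singularities in Denjoy–Carleman classes*, Selecta Math. 10 (2004), 1–28; arXiv:math/0108204.

[Bu] J.-F. Burnol, *Entrelacement de co-Poisson*, Ann. Inst. Fourier 57 (2007), 525–602.

[CDT] F. Calegari, V. Dimitrov, Y. Tang, *The unbounded denominators conjecture*, J. Amer. Math. Soc. 38 (2025).

[CG] J. B. Conrey, A. Ghosh, *On the Selberg class of Dirichlet series: small degrees*, Duke Math. J. 72 (1993), 673–693.

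[dB] L. de Branges, *Self-reciprocal functions*, J. Math. Anal. Appl. 9 (1964), 433–457.

[FKL] D. W. Farmer, S. Koutsoliotas, S. Lemurell, *Varieties via their L-functions*, arXiv:1502.00850.

[Gü] C. S. Güntürk, *One-bit sigma-delta quantization with exponential accuracy*, Comm. Pure Appl. Math. 56 (2003), 1608–1630.

[Ha] H. Hamburger, *Über die Riemannsche Funktionalgleichung der ζ-Funktion*, Math. Z. 10 (1921), 240–254.

[He] E. Hecke, *Über die Bestimmung Dirichletscher Reihen durch ihre Funktionalgleichung*, Math. Ann. 112 (1936), 664–699.

[KNS] A. Kulikov, F. Nazarov, M. Sodin, *Fourier uniqueness and non-uniqueness pairs*, arXiv:2306.14013.

[KP1] J. Kaczorowski, A. Perelli, *On the structure of the Selberg class, I: $0\le d\le1$*, Acta Math. 182 (1999), 207–241.

[KP2] J. Kaczorowski, A. Perelli, *On the structure of the Selberg class, III: Sarnak's rigidity conjecture*, Duke Math. J. 101 (2000), 529–554.

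[KP3] J. Kaczorowski, A. Perelli, *On the structure of the Selberg class, VII: $1<d<2$*, Ann. of Math. 173 (2011), 1397–1441.

[Pe] A. Perelli, *A survey of the Selberg class of L-functions, part II*, Riv. Mat. Univ. Parma (7) 3* (2004), 83–118.

[RV] D. Radchenko, M. Viazovska, *Fourier interpolation on the real line*, Publ. Math. IHÉS 129 (2019), 51–81.
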